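\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\title{Finite intervals of the Rudin-Keisler order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\into{\longrightarrow}
\def\zfc{{\sf ZFC}}
\def\rk{{\sf RK}}
\def\ma{{\sf MA}_{\sf ctble}}
\def\cc{{\mathfrak c}}
\def\BB{{\mathbb B}}
\def\SB{{\mathbb S}}
\def\PP{{\mathcal P}}
\def\GG{{\mathcal G}}
\def\res{{\upharpoonright}}
\newcommand{\bv}[1]{[\![#1]\!]}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\at}{at}
\DeclareMathOperator{\Sub}{Sub}

\begin{document}

\begin{abstract}
It is proved in \zfc\ that a finite partial order is isomorphic to an interval of the Rudin-Keisler order of the ultrafilters on $\omega$ iff it has a least and a greatest element. Consequently, this order is not dense, is not a semilattice, and has an undecidable first-order theory.
\end{abstract}

\maketitle

Kunen \cite{k72} proved, with no hypothesis beyond \zfc, that there are ultrafilters on $\omega$ that are incomparable in the Rudin-Keisler order. Many partial orders have since been embedded in that order. An embedding, however, says nothing about what lies between the points of its image, and that is our subject here.

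For ultrafilters $U$ and $V$ on countable sets, write $U \leq V$ if $U$ is the image of $V$ under some function, and $U \equiv V$ if $U \leq V \leq U$. The Rudin-Keisler order \rk\ is the resulting partial order of the $\equiv$-classes. The interval $[U,V]$, where $U \leq V$, consists of the classes of those $W$ for which $U \leq W \leq V$. Problem~61 of Hart \& van Mill \cite{hvm} asks whether every finite partial order can be embedded in \rk. Poliakov \& Saveliev showed in \zfc\ that more is true.

\bigskip

{\sc Theorem 1}: (\cite{ps}) {\em Every countable partial order can be embedded in \rk.}

\bigskip

Results that identify {\it all} of the ultrafilters in an interval have relied on additional hypotheses. Immediate successors were studied by Blass \cite[\S16]{b70}, \cite{b73}, and Rosen obtained long chains of them.

\bigskip

{\sc Theorem 2}: (\cite{ro}) {\em Assume {\sf CH}. If $U$ is a P-point, then the classes of the P-points above $U$ have an initial segment of order type $\omega_1$.}

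\bigskip

Laflamme \cite{la} forced initial segments that are descending chains. Dobrinen, Mijares \& Trujillo \cite{dmt}, using forcing or hypotheses such as {\sf CH}, obtained the embeddability orders of certain Fra\"{\i}ss\'e classes of ordered relational structures. All of these constructions produce P-points, whose existence is not provable in \zfc. Moreover, Kunen \cite{k76} showed that there need not be any minimal nonprincipal ultrafilter.

This leaves the problem of which finite intervals exist outright. As far as I know, it has been open even whether \zfc\ proves that there is a two-element interval or, in other words, whether \rk\ can consistently be dense. The following theorem of \zfc\ solves the problem.

\bigskip

{\sc Theorem 3}: {\em For every ultrafilter $W$ on $\omega$, there is a nonprincipal ultrafilter $U \geq W$ on $\omega$ with the following property. If $P$ is a countable partial order with a least element, and each element of $P$ has only finitely many predecessors, then $P$ is isomorphic to an initial segment of $\{V \in \rk : V \geq U\}$.}

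\bigskip

An initial segment is a downward closed subset. If it has a greatest element $V$, then it is the interval $[U,V]$. Thus the finite intervals are completely determined.

\bigskip

{\sc Corollary 4}: {\em For a finite partial order $P$, the following are equivalent$:$

\begin{itemize}
\item[$(a)$] $P$ has a least element and a greatest element.
\item[$(b)$] There are nonprincipal ultrafilters $U \leq V$ on $\omega$ such that $[U,V] \cong P$.
\end{itemize}}

\bigskip

Apply this to the two-element chain, and also to the six-element order in which $0 < a,b < c,d < 1$. A least upper bound of $a,b$ in \rk, or a greatest lower bound of $c,d$, would have to lie in the interval. This gives the next corollary, whose point is that it needs no hypothesis such as {\sf CH} (compare \cite{b70,b73}).

\bigskip

{\sc Corollary 5}: {\em Cofinally many ultrafilters have immediate successors in \rk. Furthermore, \rk\ is neither an upper nor a lower semilattice.}

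\bigskip

Let $T$ be the set of sentences that are true in all nonempty open intervals of \rk. Then $T$ is computable from the theory of \rk. By Corollary~4, $T$ is a subtheory of the theory of finite partial orders, and every such subtheory is undecidable \cite{eltt}.

\bigskip

{\sc Corollary 6}: {\em The first-order theory of \rk\ is undecidable.}

\bigskip

The proof of Theorem~3 has two parts. The first is a transfer theorem: if an ultrafilter exists in a ccc forcing extension by an algebra of size at most $2^{\aleph_0}$, then every Boolean ultrapower of its set of predecessors is an interval of \rk\ in the ground model. The second produces the required ultrafilters in a Cohen extension.

Notation and some standard facts are collected in \S1. The filter on which the transfer depends is constructed in \S2, and the transfer theorem is proved in \S3. In \S4 we prove a canonical Ramsey theorem for finite partial algebras. It is used in \S5 to finish the proof of Theorem~3.

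\bigskip

{\bf \S1.\@ Definitions.} Let $\cc = 2^{\aleph_0}$. Ultrafilters are on countable sets, unless they are said to be on a Boolean algebra, and they may be principal. We do not always distinguish an ultrafilter from its class. The image of $U$ under $f$ is $f(U) = \{A : f^{-1}A \in U\}$. The {\it kernel} of $f$ is the equivalence relation $f(x) = f(y)$. If $f$ and $g$ have the same kernel on some set in $U$, then $f(U) \equiv g(U)$. The following facts can be found in \cite{cn}.

\begin{itemize}
\item[(1.1)] If $g : I \into I$ has no fixed points, then $I$ can be partitioned into three sets $C$, each satisfying $g[C] \cap C = \varnothing$.
\item[(1.2)] If $g(U) = U$, then $g$ is the identity on a set in $U$. Hence, if $U \leq f(U)$, then $f$ is one-to-one on a set in $U$.
\item[(1.3)] Every countable subset of \rk\ has an upper bound.
\end{itemize}

If $F$ is a filter on $I$ and $A \subseteq I$, then $F + A$ is the filter generated by $F \cup \{A\}$. We say that $A$ is {\it null} (for $F$) if $I \backslash A \in F$. We write $A \subseteq_F A'$ if $A \backslash A'$ is null, and $A =_F A'$ if $A \triangle A'$ is null.

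For a complete Boolean algebra $\BB$, we use $\BB$-names and Boolean values $\bv{\cdots}$ as in \cite{je}, omitting the checks on ground model objects. A {\it name for} an object of some kind is a name that denotes such an object with value~$1$. The maximum principle is used without mention. Homomorphisms of Boolean algebras are required to preserve only the finite operations.

Let $\ma$ be Martin's Axiom for countable partial orders: given fewer than $\cc$ dense subsets of such an order, there is a filter meeting all of them. The complete algebra that adds $\cc$ Cohen reals is ccc, has cardinality $\cc$, and forces $\ma$.

\bigskip

{\bf \S2.\@ A Filter.} In this section and the next, $\BB$ is a complete ccc Boolean algebra with $2 \leq |\BB| \leq \cc$. We will represent $\BB$ as a quotient $\PP(I)/F$. The method is that of Kunen's independent families \cite{k72,k80}. Condition (F4) below is his $\cc$-OK property, and van Mill \cite{vm} constructed $\cc$-OK filters with prescribed ccc quotients. We need (F2) and (F3) in addition.

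Let $2^\ell$ be the set of binary sequences of length $\ell$, and let $I$ be the countable set
$$
I = \{\langle \ell,s \rangle : \ell < \omega \mbox{ and } s : 2^\ell \into \PP(2^\ell)\}.
$$
The {\it level} of $\langle \ell,s \rangle$ is $\ell$.

\bigskip

{\sc Lemma 2.1}: {\em Suppose that $W$ is a nonprincipal ultrafilter on $\omega$ and that $Q$ is a set of at most $\cc$ names for ultrafilters on $I$. Then there is a surjective homomorphism $h : \PP(I) \into \BB$ such that the filter $F = h^{-1}\{1\}$ has the following properties.

\begin{itemize}
\item[(F1)] If $U \supseteq F$ is an ultrafilter, then $U \geq W$.
\item[(F2)] If $g : I \into I$ has no fixed points, then $\bigwedge_{A \in F} h(g^{-1}A) = 0$.
\item[(F3)] If $\dot q \in Q$, then $\bigwedge_{A \in F} \bv{A \in \dot q} = 0$.
\item[(F4)] If $A_1 \supseteq A_2 \supseteq \cdots$ are in $F$, then there are $E_y \in F$ $(y \in 2^\omega)$ such that $\big(\bigcap_{y \in t} E_y\big) \backslash A_{|t|}$ is finite for every nonempty finite $t \subseteq 2^\omega$.
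\end{itemize}}

\bigskip

{\it Proof}. For $x \in 2^\omega$ and finite $t \subseteq 2^\omega$, let
$$
N(x,t) = \big\{\langle \ell,s \rangle \in I : s(x \res \ell) = \{y \res \ell : y \in t\}\big\}.
$$
If $t \neq \varnothing$, then $N(x,t)$ and $N(x,\varnothing)$ are disjoint. The letters $\sigma,\tau$ will denote finite partial functions on $2^\omega$ whose values are finite subsets of $2^\omega$. Let $N(\sigma) = \bigcap\{N(x,\sigma(x)) : x \in \dom \sigma\}$. This set meets all but finitely many levels, since it meets level $\ell$ whenever the sequences $x \res \ell$ ($x \in \dom \sigma$) are distinct.

Choose distinct $x_b \in 2^\omega$ ($b \in \BB$) so that the set $J_0$ of the remaining elements of $2^\omega$ has cardinality $\cc$. Let $Y_b = N(x_b,\varnothing)$. If, for finitely many distinct $b$, we choose either $Y_b$ or its complement, then the intersection of the chosen sets includes some $N(\tau)$ with $\dom \tau \cap J_0 = \varnothing$. Hence the $Y_b$ freely generate a subalgebra of $\PP(I)$, and there is a homomorphism $h_0$ from that subalgebra to $\BB$ such that $h_0(Y_b) = b$. Let $F_0$ be generated by $h_0^{-1}\{1\}$ and the sets $\{\langle \ell,s \rangle : \ell \in Z\}$ for $Z \in W$. Every filter extending $F_0$ satisfies (F1).

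Call $(F,J)$ {\it good} if $F \supseteq F_0$ is a filter, $J \subseteq J_0$, and no set $Y_b \cap N(\sigma)$ with $b > 0$ and $\dom \sigma \subseteq J$ is null. The pair $(F_0,J_0)$ is good. For, if $h_0(R) = 1$ and $b > 0$, then $R \cap Y_b$ includes some $N(\tau)$ as above, and $N(\tau \cup \sigma)$ meets all but finitely many levels. If $(F,J)$ is good, then $b \mapsto Y_b/F$ embeds $\BB$ in $\PP(I)/F$.

An {\it extension} of a good pair $(F,J)$ is a good pair $(F',J')$ such that $F' \supseteq F$, $J' \subseteq J$ and $J \backslash J'$ is countable. At the limit of a chain of good pairs, we take the union of the filters and the intersection of the sets $J$, and the result is good. Two observations about a good pair $(F,J)$ are immediate from the definition.

\begin{itemize}
\item[(2.1.1)] If $\dom \sigma \subseteq J$, then $(F + N(\sigma), J \backslash \dom \sigma)$ is good.
\item[(2.1.2)] If $X \subseteq I$, then either $(F + (I \backslash X),J)$ is good, or else there are $b > 0$ and $\sigma$ such that $\dom \sigma \subseteq J$ and $Y_b \cap N(\sigma) \subseteq_F X$.
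\end{itemize}

We show that each of four tasks can be accomplished by extending a given good pair $(F,J)$ with $|J| = \cc$. We keep the notation $(F,J)$ for the current pair as it is extended.

\smallskip

{\sf Task 1}: {\em Given $X \subseteq I$, arrange that $X =_F Y_e$ for some $e \in \BB$.}

We recursively choose pairwise disjoint $b_\xi > 0$ and extend the pair so that $Y_{b_\xi} \subseteq_F X$ or $Y_{b_\xi} \subseteq_F I \backslash X$. Suppose that the complement $b$ of $\bigvee_{\eta < \xi} b_\eta$ is not $0$, and apply (2.1.2) to $X \cap Y_b$. In the first case, make $X \cap Y_b$ null and let $b_\xi = b$. In the second, there are $b_\xi > 0$ and $\sigma$ with $Y_{b_\xi} \cap N(\sigma) \subseteq_F X \cap Y_b$. Add $N(\sigma)$ to $F$ by (2.1.1). Then $Y_{b_\xi} \subseteq_F X \cap Y_b$, which also shows that $b_\xi \leq b$.

Since $\BB$ is ccc, the recursion stops at a countable stage with a maximal antichain. Let $e = \bigvee\{b_\xi : Y_{b_\xi} \subseteq_F X\}$. Each $Y_{b_\xi} \cap (X \triangle Y_e)$ is null, and each $b > 0$ meets some $b_\xi$. So the second alternative of (2.1.2) fails for $X \triangle Y_e$, and we can make this set null.

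\smallskip

{\sf Task 2}: {\em Given $b > 0$ and $g : I \into I$ without fixed points, arrange that $Y_{b'} \cap g^{-1}A$ is null for some $A \in F$ and $0 < b' \leq b$.}

Perform Task~1 for the three sets given by (1.1). After shrinking $b$, we have $C \subseteq I$ and $e \geq b$ such that $g[C] \cap C = \varnothing$ and $C =_F Y_e$. Pick $x \in J$, let $Z = N(x,\varnothing)$, and apply (2.1.2) to
$$
X = Y_b \cap (Z \triangle g^{-1}Z).
$$

Suppose first that $Y_{b'} \cap N(\sigma) \subseteq_F X$, where $b' > 0$. We can assume that $x \in \dom \sigma$. Add $N(\sigma)$ to $F$, and let $A$ be whichever of $Z$ and $I \backslash Z$ includes $N(\sigma)$. Then $A \in F$ and $Y_{b'} \subseteq_F X \cap A$. Thus $b' \leq b$, and we are done because $X \cap A$ is disjoint from $g^{-1}A$.

Otherwise, make $X$ null and let $A = I \backslash (C \triangle Z)$. We check that $(F + A, J \backslash \{x\})$ is good. Given $a > 0$ and $\sigma$ with $\dom \sigma \subseteq J \backslash \{x\}$, shrink $a$ so that $a \leq e$ or $a \wedge e = 0$. Extend $\sigma$ to $\tau$ by letting $\tau(x)$ be empty in the first case and nonempty in the second. Then $Y_a \cap N(\tau)$ is not null for $F$, and $Y_a \cap N(\tau) \subseteq_F A$, as required. Now, if $i \in (Y_b \cap C \cap A) \backslash X$, then $i \in Z$, so $g(i) \in Z \backslash C$, and so $g(i) \notin A$. Hence $Y_b \cap g^{-1}A$ is null for $F + A$.

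\smallskip

{\sf Task 3}: {\em Given $b > 0$ and $\dot q \in Q$, arrange that $b \wedge \bv{A \notin \dot q} > 0$ for some $A \in F$.}

Pick $x \in J$. One of the disjoint sets $N(x,\varnothing)$ and $N(x,\{x\})$ can serve as $A$. Add it to $F$ by (2.1.1).

\smallskip

{\sf Task 4}: {\em Given $A_1 \supseteq A_2 \supseteq \cdots$ in $F$, add sets $E_y$ as in} (F4).

Pick $x \in J$, and let
$$
E_y = \{\langle \ell,s \rangle : y \res \ell \in s(x \res \ell) \mbox{ and } \langle \ell,s \rangle \in A_{|s(x \res \ell)|}\}.
$$
If $t$ is finite and nonempty, then $\bigcap_{y \in t} E_y \supseteq N(x,t) \cap A_{|t|}$. Therefore, adding all the $E_y$ to $F$ and removing $x$ from $J$ gives a good pair. If $\langle \ell,s \rangle \in \bigcap_{y \in t} E_y$ and the sequences $y \res \ell$ ($y \in t$) are distinct, then $|s(x \res \ell)| \geq |t|$, so $\langle \ell,s \rangle \in A_{|t|}$. Since each level is finite, the $E_y$ are as required.

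\smallskip

Starting with $(F_0,J_0)$, perform all instances of these tasks in a recursion of length $\cc$. Each decreasing sequence of subsets of $I$ is listed cofinally often, and Task~4 is performed for it whenever its terms are in the current filter. At each stage, fewer than $\cc$ elements have been removed from $J_0$, so the recursion can continue. Let $F$ be the final filter. By Task~1, the embedding $b \mapsto Y_b/F$ is onto, and we let $h(X)$ be the unique $e$ such that $X =_F Y_e$. Tasks~2 and~3 give (F2) and (F3). Task~4 gives (F4) because $\cc$ has uncountable cofinality. \qed

\bigskip

For a homomorphism $k : \PP(I) \into \BB$, let $\at(k) = \bigvee_{i \in I} k(\{i\})$. We use (F4) only through the next lemma, which is a Boolean-valued form of Kunen's proof that OK-points are weak P-points.

\bigskip

{\sc Lemma 2.2}: {\em Suppose that $F$ satisfies {\rm (F4)} and that $k_n : \PP(I) \into \BB$ $(n < \omega)$ are homomorphisms such that $\bigwedge_{A \in F} k_n(A) = 0$ for each $n$. Then there is $E \in F$ such that $k_n(E) \leq \at(k_n)$ for all $n$.}

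\bigskip

{\it Proof}. Since $\BB$ is ccc, there are $A_1 \supseteq A_2 \supseteq \cdots$ in $F$ such that $\bigwedge_m k_n(A_m) = 0$ for all $n$. Let the $E_y$ be as in (F4). Fix $n$ and $m$, and let
$$
a_y = k_n(E_y) \wedge \neg k_n(A_m) \wedge \neg \at(k_n).
$$
The meet of the $a_y$ for any $m$ distinct indices is $0$. Below any $b > 0$ there is $b' > 0$ that meets $a_y$ for fewer than $m$ indices $y$: intersect $b$ with as many of the $a_y$ as is possible without getting $0$. A maximal antichain of such $b'$ is countable, and each nonzero $a_y$ meets one of its members. So $a_y = 0$ for all but countably many $y$.

Thus, there is a single $y$ for which $a_y = 0$ for every choice of $n$ and $m$. Since $\bigvee_m \neg k_n(A_m) = 1$, we can let $E = E_y$. \qed

\bigskip

{\bf \S3.\@ The Proof, I.} Let $u$ be an ultrafilter on $\BB$, and let $\dot p$ be a name for an ultrafilter on $\omega$. Let $R$ consist of the names $\dot q$ for ultrafilters on $\omega$ such that $\bv{\dot q \leq \dot p} = 1$, where names that are equal with value $1$ are identified. The relation $\bv{\dot q \leq \dot r} \in u$ quasi-orders $R$, and the associated partial order is the Boolean ultrapower, modulo $u$, of the set of predecessors of $\dot p$. The following theorem says that it is isomorphic to an interval of \rk. No genericity is required of $u$.

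\bigskip

{\sc Theorem 3.1}: {\em Suppose that $W$ is a nonprincipal ultrafilter on $\omega$. Then there are ultrafilters $U \geq W$ and $U * \dot q \geq U$ $(\dot q \in R)$ such that$:$

\begin{itemize}
\item[$(a)$] if $\dot q,\dot r \in R$, then $U * \dot q \leq U * \dot r$ iff $\bv{\dot q \leq \dot r} \in u;$
\item[$(b)$] if $U \leq V \leq U * \dot p$, then $V \equiv U * \dot q$ for some $\dot q \in R$.
\end{itemize}}

\bigskip

The proof occupies this section. Since $\BB$ is ccc and $|\BB| \leq \cc$, there are, up to equality with value $1$, at most $\cc$ names $\dot f$ for functions from $\omega$ to $I$. Let $Q$ be the set of the corresponding names $\dot f(\dot p)$. Notice that $\dot f(\dot q) \in Q$ for every such $\dot f$ and every $\dot q \in R$. Get $h$ and $F$ from Lemma~2.1, and let $U = h^{-1}[u]$. Then $F \subseteq U$, so $U \geq W$. (Pulling back an ultrafilter from a quotient algebra in this way is familiar from the work on Keisler's order; see \cite{ms}.)

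Let $\pi : I \times \omega \into I$ be the projection. For $X \subseteq I \times \omega$, let $X^n = \{i : \langle i,n \rangle \in X\}$, and let $X^\circ$ be the name for a subset of $\omega$ such that
$$
\bv{n \in X^\circ} = h(X^n)
$$
for all $n$. Since $h$ is onto, every name for a subset of $\omega$ is equal, with value $1$, to some $X^\circ$. For $\dot q \in R$, define the homomorphism $h_{\dot q} : \PP(I \times \omega) \into \BB$ and the ultrafilter $U * \dot q$ by
$$
h_{\dot q}(X) = \bv{X^\circ \in \dot q}, \qquad U * \dot q = h_{\dot q}^{-1}[u].
$$
Then $h_{\dot q}(A \times \omega) = h(A)$, so $\pi(U * \dot q) = U$. Also,
\begin{equation}\tag{3.1}
U * \dot q = U * \dot r \Longleftrightarrow \bv{\dot q = \dot r} \in u.
\end{equation}
The implication from right to left is clear. For the other, choose $X$ such that $\bv{X^\circ \in \dot q \backslash \dot r} = \bv{\dot q \neq \dot r}$.

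Countable antichains can be lifted through $h$. That is, if $b_m \in \BB$ ($m < \omega$) are pairwise disjoint, then there is $\varphi : I \into \omega$ such that
\begin{equation}\tag{3.2}
h(\varphi^{-1}\{m\}) \geq b_m \quad \mbox{for all } m.
\end{equation}
To get $\varphi$, choose a preimage of each $b_m$, remove from it the finitely many earlier ones, and let $\varphi$ be $m$ on what is left, and $0$ at the points not covered. If $\bigvee_m b_m = 1$, then equality must hold in (3.2).

Say that $f : I \times \omega \into \omega$ {\it represents} the name $\dot f$ for a function from $\omega$ to $\omega$ if
$$
h(\{i : f(i,n) = m\}) = \bv{\dot f(n) = m}
$$
for all $n,m$. By (3.2), every such name is represented. A function $f$ represents some name iff, for each $n$, the left sides have supremum $1$. Let $\hat f(i,n) = \langle i,f(i,n) \rangle$. If $f$ represents $\dot f$, then $h((\hat f^{-1}X)^n)$ and $h(X^m)$ agree below $\bv{\dot f(n) = m}$. Hence $(\hat f^{-1}X)^\circ = \dot f^{-1}X^\circ$ with value $1$, and therefore
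\begin{equation}\tag{3.3}
\hat f(U * \dot q) = U * \dot f(\dot q).
\end{equation}

The interval $[U,U * \dot q]$ depends on all the maps that send $U * \dot q$ to $U$. The filter $F$ was designed so that there is essentially only one.

\bigskip

{\sc Lemma 3.2}: {\em If $\dot q \in R$, $g : I \times \omega \into I$ and $g(U * \dot q) = U$, then $g$ agrees with $\pi$ on a set in $U * \dot q$.}

\bigskip

{\it Proof}. Suppose not. By changing $g$ outside a set in $U * \dot q$, we can assume that $g(i,n) \neq i$ for all $i,n$. Define homomorphisms $k_n,k : \PP(I) \into \BB$ by
$$
k_n(A) = h(\{i : g(i,n) \in A\}), \qquad k(A) = h_{\dot q}(g^{-1}A).
$$
By (F2) and Lemma~2.2, there is $E \in F$ such that $k_n(E) \leq \at(k_n)$ for all $n$. Let $\dot f$ be a name for a function from $\omega$ to $I$ such that $\bv{\dot f(n) = i} \geq k_n(\{i\})$ for all $n,i$. If $A \subseteq E$, then $k_n(A) \leq \at(k_n)$, so
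$$
\bv{n \in (g^{-1}A)^\circ} = k_n(A) = \bigvee_{i \in A} k_n(\{i\}) \leq \bv{\dot f(n) \in A}.
$$
It follows that $k(A) \leq \bv{A \in \dot f(\dot q)}$ for all $A \subseteq E$. Since $E \in F$ and $\dot f(\dot q) \in Q$, we get from (F3) that $\bigwedge_{A \in F} k(A) = 0$.

Apply Lemma~2.2 again, this time to $k$ alone, getting $E' \in F$ such that $k(E') \leq \at(k)$. Since $E' \in U = g(U * \dot q)$, we have $k(E') \in u$, and so $\at(k) \in u$. By (3.2), with $I$ as the index set, there is $\varphi : I \into I$ such that $h(\varphi^{-1}\{j\}) \geq k(\{j\})$ for all $j \in I$. The set
$$
T = \{\langle i,n \rangle : g(i,n) = \varphi(i)\}
$$
includes $g^{-1}\{j\} \cap (\varphi^{-1}\{j\} \times \omega)$, so $h_{\dot q}(T) \geq k(\{j\})$ for each $j$. Hence $h_{\dot q}(T) \geq \at(k)$, and $T \in U * \dot q$.

Thus, $\varphi(U) = g(U * \dot q) = U$. By (1.2), $\varphi$ is the identity on some $A \in U$. But then $g(i,n) = i$ on the nonempty set $T \cap (A \times \omega)$, which is a contradiction. \qed

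\bigskip

{\it Proof of Theorem 3.1}. $(a)$ If $\bv{\dot q \leq \dot r} \in u$, then $\bv{\dot q = \dot f(\dot r)} \in u$ for some $\dot f$. So $U * \dot q \leq U * \dot r$ by (3.1) and (3.3).

Conversely, suppose that some function maps $U * \dot r$ to $U * \dot q$. Its first coordinate maps $U * \dot r$ to $U$. By Lemma~3.2, we can therefore assume that the function is $\hat g$ for some $g : I \times \omega \into \omega$. We will modify $g$ so that it represents a name. Let
$$
s_n = \bigvee_{m < \omega} h(\{i : g(i,n) = m\}),
$$
choose $S_n \subseteq I$ such that $h(S_n) = s_n$, and let
$$
X = \{\langle i,m \rangle : \mbox{for all } n \leq m, \mbox{ if } g(i,n) = m, \mbox{ then } i \in S_n\}.
$$
Each $X^m$ is a finite intersection of sets in $F$. Hence $X \in U * \dot q$, and $Y = \hat g^{-1}X$ is in $U * \dot r$. If $\langle i,n \rangle \in Y$, then either $g(i,n) < n$ or $i \in S_n$. So $h(Y^n) \leq s_n$. Let $f$ agree with $g$ on $Y$ and be $0$ elsewhere. Then
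$$
\bigvee_{m < \omega} h(\{i : f(i,n) = m\}) \geq \neg h(Y^n) \vee \big(h(Y^n) \wedge s_n\big) = 1,
$$
so $f$ represents a name $\dot f$. By (3.3), $U * \dot q = \hat f(U * \dot r) = U * \dot f(\dot r)$. By (3.1), $\bv{\dot q = \dot f(\dot r)} \in u$.

\smallskip

$(b)$ We can assume that $V$ is on $\omega$. Let $V = g(U * \dot p)$ and $U = \varphi(V)$. By Lemma~3.2, $\varphi g$ agrees with $\pi$ on a set in $U * \dot p$. On that set, $g$ and $\hat g$ have the same kernel. Let $f(i,n)$ be the least $m$ such that $g(i,m) = g(i,n)$. Then $\hat f$ and $\hat g$ have the same kernel. Since $f(i,n) \leq n$, the function $f$ represents a name $\dot f$. Hence, $V \equiv \hat f(U * \dot p) = U * \dot f(\dot p)$. \qed

\bigskip

{\bf \S4.\@ Canonical Relations.} From now on, a {\it structure} is a linearly ordered set, possibly empty, with one partial binary operation and partial unary operations $c_0,c_1,c_2,\ldots\,$. We call it {\it finite} if its universe is finite and all but finitely many of its operations are nowhere defined. A {\it substructure} is a subset that is closed under the operations, with the induced order and operations. An {\it embedding} is an isomorphism onto a substructure, and the image of an embedding of $A$ is a {\it copy} of $A$. Because of the order, there is at most one isomorphism between two finite structures.

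A structure is a {\it free amalgam} of its substructures $D_0,\ldots,D_m$ over $E$ if it is their union, any two of them intersect in $E$, and its binary operation is defined only on pairs that lie within one of the $D_j$. In forming a free amalgam, we may use any linear order that extends the orders of the $D_j$. A {\it disjoint union} is a free amalgam over $\varnothing$.

Without their orders, the finite structures form a free amalgamation class in the sense of Evans, Hubi\v{c}ka \& Ne\v{s}et\v{r}il, an undefined value being treated as the empty set. So the following is a special case of their theorem.

\bigskip

{\sc Theorem 4.1}: (\cite[Theorem~1.3]{ehn}) {\em If $D,B$ are finite structures and $1 \leq m < \omega$, then there is a finite structure $C$ such that, whenever the copies of $D$ in $C$ are colored with $m$ colors, there is a copy of $B$ in $C$ in which all copies of $D$ have the same color.}

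\bigskip

There are only countably many isomorphism types of finite structures, so they have a Fra\"{\i}ss\'e limit $K$. It is the union of a chain $K_0 \subseteq K_1 \subseteq \cdots$ of finite substructures. If $D$ is a substructure both of $K$ and of a finite structure $D'$, then $D'$ embeds in $K$ over $D$, that is, by a map that is the identity on $D$. Every isomorphism between finite substructures of $K$ extends to an automorphism. Let $G$ be the automorphism group of $K$, and let $G_D$ be the pointwise stabilizer of $D$.

The next lemma adapts a familiar argument about free amalgamation (compare \cite{mt}) to the presence of the order and the operations.

\bigskip

{\sc Lemma 4.2}: {\em Suppose that $D,E$ are finite substructures of $K$ and that $H$ is a subgroup of $G$ that includes $G_D$ and $G_E$. Then $H$ includes $G_{D \cap E}$.}

\bigskip

{\it Proof}. Consider embeddings $\alpha : D \into K$ that are the identity on $D \cap E$. Let $[\alpha]$ be the coset $gH$, where $g \in G$ extends $\alpha$. This does not depend on $g$, since $G_D \subseteq H$. Say that $\alpha$ and $\beta$ are {\it adjacent} if $\alpha[D] \cup \beta[D]$ is a substructure of $K$ that is a free amalgam of $\alpha[D]$ and $\beta[D]$ over $D \cap E$, and
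\begin{equation}\tag{4.2.1}
\max(\alpha(a),\beta(a)) < \min(\alpha(b),\beta(b)) \quad \mbox{whenever } a < b \mbox{ in } D.
\end{equation}

\smallskip

{\sf Claim}: If $\alpha$ and $\beta$ are adjacent, then $[\alpha] = [\beta]$.

\smallskip

After applying an automorphism, we can assume that $\alpha$ is the identity. Let $C \supseteq D \cup E$ be a finite substructure of $K$. Form a free amalgam over $E$ of $C$ and a second copy of $C$. Order it by putting the duplicate $a'$ of each $a \in C \backslash E$ immediately next to $a$; when $a \in D \backslash E$, put $a'$ on the same side of $a$ as $\beta(a)$. Embed this amalgam in $K$ over $C$, and let $g \in G_E$ take each $a \in C \backslash E$ to $a'$.

Then $D \cup g[D]$ is a substructure that is a free amalgam of $D$ and $g[D]$ over $D \cap E$. The map that is the identity on $D$ and takes $g(a)$ to $\beta(a)$ is an isomorphism from $D \cup g[D]$ onto $D \cup \beta[D]$; it preserves the order by (4.2.1) and the choice of sides. Extend it to $k \in G_D$. Then $kg \in H$ and $kg$ extends $\beta$, proving the Claim.

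\smallskip

Now let $g \in G_{D \cap E}$. Let $C \supseteq D \cup g[D]$ be a finite substructure of $K$, and identify it, as an ordered set, with a set of real numbers. For $m \geq 2$ and $j \leq m$, define $\alpha_j$ on $D$ by
$$
\alpha_j(a) = (1 - j/m)a + (j/m)g(a).
$$
These maps are increasing and are the identity on $D \cap E$. If $m$ is large enough, then each pair $\alpha_j,\alpha_{j+1}$ satisfies (4.2.1). Perturb the values $\alpha_j(a)$, for $0 < j < m$ and $a \in D \backslash E$, so that they are distinct and not in $C$, while preserving these inequalities. Give $\alpha_j[D]$ the operations copied from $D$, form the free amalgam of $C,\alpha_1[D],\ldots,\alpha_{m-1}[D]$ over $D \cap E$ with the order of the reals, and embed it in $K$ over $C$. Consecutive $\alpha_j$ are now adjacent. By the Claim, $H = [\alpha_0] = [\alpha_m] = gH$. \qed

\bigskip

Let $A$ be a finite structure. For a structure $C$, let $\Sub_A(C)$ be the set of substructures of $C$ that embed in $A$. A {\it core map} for $A$ assigns to each structure $x$ that embeds in $A$ a substructure $\kappa(x)$ of $x$, in such a way that every isomorphism from $x$ to $y$ takes $\kappa(x)$ onto $\kappa(y)$. There are only finitely many core maps for $A$. An equivalence relation $\sim$ is {\it canonical on} $B$, with core map $\kappa$, if for all $x,y \in \Sub_A(B)$:

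\begin{itemize}
\item[(C1)] if $x \sim y$, then $\kappa(x) = \kappa(y)$;
\item[(C2)] if $x \cong y$ and $\kappa(x) = \kappa(y)$, then $x \sim y$.
\end{itemize}

\bigskip

{\sc Lemma 4.3}: {\em If $A,B$ are finite structures, then there is a finite structure $C$ such that every equivalence relation on $\Sub_A(C)$ is canonical on some copy of $B$ in $C$.}

\bigskip

{\it Proof}. Call an equivalence relation on $\Sub_A(C)$ {\it bad} if it is canonical on no copy of $B$, and {\it homogeneous} if it is preserved by all isomorphisms between finite substructures of $C$. Both properties pass to substructures of $C$. Suppose that every finite $C$ has a bad relation.

Then every finite $C$ has a bad homogeneous relation. To see this, take a bad relation on a finite structure $C^*$. For each substructure $D$ of $C$, color each copy of $D$ in $C^*$ by the relation that it induces on $\Sub_A(D)$. If $C^*$ was obtained by applying Theorem~4.1 successively, once for each $D$, then some copy of $C$ is monochromatic for all of these colorings. The restriction of the relation to that copy is bad and homogeneous.

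By K\"{o}nig's Lemma, applied to $K_0 \subseteq K_1 \subseteq \cdots$, there is a bad homogeneous relation $\sim$ on $\Sub_A(K)$. So $G$ permutes the $\sim$-classes. Let $H_x$ be the stabilizer of the class of $x$. It includes $G_x$. By Lemma~4.2, there is a least finite substructure $\kappa(x)$ of $K$ such that $G_{\kappa(x)} \subseteq H_x$. Then $\kappa(x) \subseteq x$, and $\kappa(g[x]) = g[\kappa(x)]$ for all $g \in G$, so $\kappa$ determines a core map.

Condition (C1) holds because $H_x$ depends only on the class of $x$. For (C2), suppose that $x \cong y$ and $\kappa(x) = \kappa(y)$, and let $g \in G$ take $x$ onto $y$. Then $g$ maps the finite ordered set $\kappa(x)$ onto itself. Hence $g \in G_{\kappa(x)} \subseteq H_x$, and $x \sim y$. Thus $\sim$ is canonical on $K$, which contains a copy of $B$. This is a contradiction. \qed

\bigskip

{\bf \S5.\@ The Proof, II.} We now turn Lemma~4.3 into a family of ultrafilters. The use of canonical Ramsey theorems to compute Rudin-Keisler predecessors is well established, and \cite{dmt} carries it out for relational structures. A parallel method for countable models of arithmetic is due to Schmerl \cite{sc}; with it, Abdul-Quader \cite{aq} recently realized every finite lattice as a lattice of elementary substructures. The use of $\ma$ follows Canjar's construction of selective ultrafilters \cite{ca}.

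\bigskip

{\sc Theorem 5.1}: {\em Assume $\ma$. There are ultrafilters $p_A$, one for each isomorphism type of finite structures $A$, such that$:$

\begin{itemize}
\item[$(a)$] $p_D \leq p_E$ iff $D$ embeds in $E;$
\item[$(b)$] if $p_\varnothing \leq q \leq p_A$, then $q \equiv p_D$ for some substructure $D$ of $A$.
\end{itemize}}

\bigskip

{\it Proof}. Let $X$ be the countable set of pairs $\langle n,x \rangle$, where $n < \omega$ and $x$ is a substructure of $K_n$. Let $X_A = \{\langle n,x \rangle \in X : x \cong A\}$. Call $Z \subseteq X$ {\it large} if it meets every $X_A$, and $\langle n,y \rangle \in Z$ whenever $\langle n,x \rangle \in Z$ and $y$ is a substructure of $x$. A {\it base} is a nonempty family of large sets that is closed under finite intersections. For $Y \subseteq \omega$, let $Z|Y = \{\langle n,x \rangle \in Z : n \in Y\}$.

\begin{itemize}
\item[(5.1.1)] If $\GG$ is a base and $\omega = Y_0 \cup \cdots \cup Y_m$, then for some $j$, the family $\GG \cup \{X|Y_j\}$ extends to a base.
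\end{itemize}

For otherwise, there are $Z_j \in \GG$ and finite structures $B_j$ such that $Z_j|Y_j$ misses $X_{B_j}$. Then $\bigcap_j Z_j$ misses $X_B$, where $B$ is a disjoint union of the $B_j$.

We will construct a base $\GG$ with the following two properties.

\begin{itemize}
\item[(G1)] If $Y \subseteq \omega$, then $X|Y$ or $X|(\omega \backslash Y)$ is in $\GG$.
\item[(G2)] If $A$ is a finite structure and $f : X \into \omega$, then there are $Z \in \GG$ and a core map $\kappa$ for $A$ such that, whenever $\langle n,x \rangle, \langle m,y \rangle \in Z$ and $x,y$ embed in $A$:
\begin{itemize}
\item[(i)] if $n = m$, $x \cong y$ and $\kappa(x) = \kappa(y)$, then $f(n,x) = f(m,y)$;
\item[(ii)] if $f(n,x) = f(m,y)$ and $\kappa(x),\kappa(y)$ are nonempty, then $n = m$ and $\kappa(x) = \kappa(y)$.
\end{itemize}
\end{itemize}

There are $\cc$ requirements. We meet them one at a time, starting with the base $\{X\}$. At each step we add finitely many sets and close under finite intersections, so the current base $\GG'$ always has cardinality less than $\cc$. Instances of (G1) are met by (5.1.1).

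Consider an instance $A,f$ of (G2). A {\it block} is a triple $\langle n,B,\kappa \rangle$ such that $\langle n,B \rangle \in X$ and the kernel of $x \mapsto f(n,x)$ is canonical on $B$ with core map $\kappa$. Its {\it index} is $n$, and its {\it values} are the numbers $f(n,x)$, where $x \in \Sub_A(B)$ and $\kappa(x) \neq \varnothing$. A {\it condition} is a finite set of blocks, no two of which share an index or a value. The conditions, ordered by extension, form a countable partial order.

\smallskip

{\sf Claim}: If $Z \in \GG'$ and $B$ is a finite structure, then the conditions that contain a block $\langle n,B',\kappa \rangle$ with $\langle n,B' \rangle \in Z \cap X_B$ are dense.

\smallskip

Suppose that the blocks in a given condition have $v$ values in all. Let $B^*$ be a disjoint union of $v+1$ copies of $B$, and get $C$ from Lemma~4.3 for $A$ and $B^*$. Enlarge $C$ so that it does not embed in $K_m$ for any index $m$ used in the condition. Pick $\langle n,C' \rangle \in Z \cap X_C$. Then $n$ is a new index, and the kernel of $x \mapsto f(n,x)$ is canonical, with some core map $\kappa$, on a copy of $B^*$ in $C'$. Each of the $v+1$ disjoint copies $B'$ of $B$ within it gives a block $\langle n,B',\kappa \rangle$. By (C1), no two of these blocks share a value. So one of them avoids all $v$ of the old values and can be added to the condition. This proves the Claim.

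\smallskip

By $\ma$, there is a filter meeting all of these dense sets. Let $Z^*$ be the set of all $\langle n,x \rangle$ such that $x$ is a substructure of $B$ for some block $\langle n,B,\kappa \rangle$ occurring in the filter. Then $Z^* \cap Z$ is large for each $Z \in \GG'$, so we can add $Z^*$ to the base. Partition $\omega$ into finitely many pieces according to the core map of the block having index $n$, with one more piece for the unused indices. By (5.1.1), we can add $X|Y$ for one of the pieces $Y$. Then $Z^*|Y$ is as required by (G2). This completes the construction of $\GG$. Clearly, (G2) also applies to functions from $X$ into any countable set.

Let $p_A$ be the filter on $X_A$ generated by $\{Z \cap X_A : Z \in \GG\}$. To see that it is an ultrafilter, apply (G2) to $A$ and a two-valued function $f$. Since $Z$ is large, it contains three pairs $\langle n,x \rangle$ in which the $x$'s are disjoint copies of $A$. So (ii) forces $\kappa(A) = \varnothing$. By (i), $f(n,x)$ depends only on $n$ on the set $Z \cap X_A$. By (G1), $f$ is constant on a set in $p_A$.

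If $D$ is a substructure of $A$, define $\pi_D : X_A \into X_D$ by $\pi_D(n,x) = \langle n,y \rangle$, where $y$ is the image of $D$ under the isomorphism from $A$ to $x$. Since $\pi_D$ maps $Z \cap X_A$ into $Z \cap X_D$ for each large $Z$, we have $\pi_D(p_A) = p_D$. This proves one direction of $(a)$. Furthermore:

\begin{itemize}
\item[(5.1.2)] If $D \neq A$, then $\pi_D$ is not one-to-one on any set in $p_A$.
\end{itemize}

This is because each large set meets $X_B$, where $B$ is a free amalgam of two copies of $A$ over $D$. In particular, by (1.2), $p_A \not\leq p_\varnothing$ when $A \neq \varnothing$.

We prove $(b)$. Let $q = f(p_A)$, extend $f$ to $X$, apply (G2), and let $D = \kappa(A)$. If $D \neq \varnothing$, then (i) and (ii) say that $f$ and $\pi_D$ have the same kernel on $Z \cap X_A$, so $q \equiv p_D$. If $D = \varnothing$, then (i) implies that $q \leq p_\varnothing$, so $q \equiv p_\varnothing$.

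For the other direction of $(a)$, suppose that $\varphi : X_E \into X_D$ and $\varphi(p_E) = p_D$. We can assume that $D \neq \varnothing$ and $D \not\cong E$, so that $X_D$ and $X_E$ are disjoint. Let $f : X \into X$ agree with $\varphi$ on $X_E$ and be the identity elsewhere. Apply (G2) to $f$, with $A$ a disjoint union of $D$ and $E$. Since $f$ is one-to-one on $X_D$, (i) and (5.1.2) imply that $\kappa(D) = D$. Since $p_D \not\leq p_\varnothing$, (i) implies that $\kappa(E) \neq \varnothing$. Because $\varphi^{-1}(Z \cap X_D) \in p_E$, there is $\langle n,x \rangle \in Z \cap X_E$ such that $\varphi(n,x) = \langle m,y \rangle \in Z$. Then $f(n,x) = f(m,y)$, so (ii) gives $y = \kappa(y) = \kappa(x)$. Thus, $y$ is a substructure of $x$, and $D$ embeds in $E$. \qed

\bigskip

Let $\SB$ be the set of isomorphism types of finite structures, partially ordered by embeddability. The operations were introduced for the sake of the next lemma.

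\bigskip

{\sc Lemma 5.2}: {\em Suppose that $P$ is a countable partial order with a least element and that each element of $P$ has only finitely many predecessors. Then $P$ is isomorphic to an initial segment of $\SB$.}

\bigskip

{\it Proof}. Assume that the universe of $P$ is a subset of $\omega$ and that its least element is $0$. Let $A_0 = \varnothing$. For $r \neq 0$, let $A_r$ be the set of all strictly $P$-decreasing sequences of nonzero elements that begin with $r$. Order $A_r$ lexicographically, using the usual order of $\omega$ and putting each sequence before its proper extensions. The binary operation gives the longest common initial segment of two sequences. If $\sigma$ has last term $s$, let $c_s(\sigma) = \sigma$, and let $c_t(\sigma) = \sigma^\frown t$ whenever $0 <_P t <_P s$. All other values $c_t(\sigma)$ are undefined. Then $A_r$ is a finite structure.

A nonempty substructure of $A_r$ contains the longest common initial segment $\sigma$ of all its members. Being closed under the $c_t$, it consists of all the extensions of $\sigma$. Conversely, the extensions of any $\sigma \in A_r$ form a substructure, and it is isomorphic to $A_s$, where $s$ is the last term of $\sigma$. Thus the substructures of $A_r$ are, up to isomorphism, exactly the $A_s$ with $s \leq_P r$. Finally, if $s \neq 0$ and $A_s$ embeds in $A_r$, then $c_s$ has a fixed point in $A_r$, so $s \leq_P r$. Hence $r \mapsto A_r$ is the required isomorphism. \qed

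\bigskip

{\it Proof of Theorem 3}. We can assume that $W$ is nonprincipal. Let $\BB$ be the complete algebra that adds $\cc$ Cohen reals, and let $u$ be any ultrafilter on $\BB$. Forcing does not change $\SB$, and $\BB$ forces $\ma$. So there are names $\dot p_A$ ($A \in \SB$) for ultrafilters on $\omega$ that satisfy $(a)$ and $(b)$ of Theorem~5.1 with value $1$. By (1.3), there is a name $\dot p$ for an ultrafilter on $\omega$ that is above all of them. Apply Theorem~3.1, and let $V_A = U * \dot p_A$.

By Theorem~3.1$(a)$, $V_D \leq V_E$ iff $D$ embeds in $E$. Suppose that $V_\varnothing \leq V \leq V_A$. By Theorem~3.1, there is $\dot q \in R$ such that $V \equiv U * \dot q$ and $\bv{\dot p_\varnothing \leq \dot q \leq \dot p_A} \in u$. Now
$$
\bv{\dot p_\varnothing \leq \dot q \leq \dot p_A} \leq \bigvee\big\{\bv{\dot q \equiv \dot p_D} : D \mbox{ is a substructure of } A\big\}.
$$
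This join is finite, so one of its terms is in $u$. For the corresponding $D$, we have $V \equiv V_D$.

Thus, $A \mapsto V_A$ is an isomorphism from $\SB$ onto an initial segment of $\{V \in \rk : V \geq V_\varnothing\}$. Since $V_\varnothing \geq W$, Lemma~5.2 shows that a copy of $V_\varnothing$ on $\omega$ is the ultrafilter required by Theorem~3. \qed

\bigskip

{\sc Remark}: One cannot require in Theorem~3 that $U \equiv W$ for every $W$, even if $U$ is allowed to be principal, since in Kunen's model \cite{k76} the principal ultrafilters have no immediate successor. I do not know whether \zfc\ proves that every nonprincipal ultrafilter has one. Nor do I know whether \zfc\ proves that \rk\ has a countably infinite interval; the finiteness of the last join is essential to the proof above.

\bigskip

\end{document}
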